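\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setenumerate{label=(\arabic*),itemsep=\smallskipamount,topsep=3pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
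\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Gr}{Gram}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\title{Undistorted hyperbolic groups without Anosov representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every uniform lattice in $\Sp(p,q)$, $p\ge7$, $q\ge2$, contains a quasi-isometrically embedded hyperbolic subgroup that has no Anosov representation into any semisimple Lie group. In fact, no representation of this subgroup has a singular value gap tending to infinity. This answers a question on linear hyperbolic groups recorded by Dey and Tsouvalas, and shows that the answer does not change for undistorted linear groups. The same groups act cocompactly on closed convex subsets of properly convex projective domains, yet have no convex cocompact representation in any dimension.
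\end{abstract}

\maketitle

\section{Introduction}

A representation of a finitely generated group is Anosov, in the sense of Labourie \cite{Lab} and Guichard--Wienhard \cite{GW}, when the ratio of two consecutive singular values grows exponentially with word length \cite{KLP,BPS}. The group is then hyperbolic and the representation is a quasi-isometric embedding. In rank 1, every quasi-isometric embedding is Anosov. In higher rank this fails, even for free groups \cite[App. A]{GGKW}, and even for open sets of representations \cite{Ts1,Ts2}.

These counterexamples concern particular representations, and one may hope to find a better representation of the same group. There is much evidence for this hope. All cubulated hyperbolic groups have Anosov representations \cite{DFWZ}. So do many amalgams and HNN extensions of rank 1 lattices, including some that are discrete in no rank 1 Lie group \cite{DT}.

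\begin{question}\label{ques}
Does every linear hyperbolic group admit an Anosov representation? Does it, at least, if it embeds quasi-isometrically in a semisimple Lie group?
\end{question}

The first question is part of \cite[Question 1.1]{DT} and is listed as open in \cite[\S1]{DoT}. The known constructions of hyperbolic groups without Anosov representations \cite{Kap,CST,TT} produce nonlinear groups. We answer both questions in the negative.

Semisimple Lie groups will be real, with finite center and finitely many components. Let $\Theta$ be a nonempty set of simple restricted roots. A representation $\rho$ is \emph{$\Theta$-divergent} if every root in $\Theta$ tends to infinity on the Cartan projection of $\rho(\gamma)$ as $\gamma$ leaves every finite set. Every $\Theta$-Anosov representation is $\Theta$-divergent.

\begin{maintheorem}\label{main}
Let $p\ge7$ and $q\ge2$. Every uniform lattice in $\Sp(p,q)$ contains a torsion-free hyperbolic subgroup $\Gamma$ with the following properties:
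\begin{enumerate}
\item $\Gamma$ is quasi-isometrically embedded in $\Sp(p,q)$.
\item No finite-index subgroup of $\Gamma$ has a $\Theta$-divergent representation into any semisimple Lie group, for any $\Theta$. In particular, $\Gamma$ has no Anosov representation.
\item If a finite-index subgroup of $\Gamma$ embeds discretely in a semisimple Lie group, then the Lie algebra of that Lie group contains $\mathfrak{sp}(7,2)$.
\end{enumerate}
\end{maintheorem}

These groups satisfy a geometric condition that is much stronger than (1). Following Danciger--Gu\'eritaud--Kassel \cite[Def. 1.9]{DGK1}, an infinite discrete subgroup of $\mathsf{PGL}_d(\R)$ is \emph{naively convex cocompact} if it preserves a properly convex open set $\Omega\subset\mathbb P(\R^d)$ and acts cocompactly on a nonempty closed convex subset of $\Omega$. It is \emph{convex cocompact} if, for some $\Omega$, this subset can be taken to be the convex hull of the accumulation points of all orbits. A hyperbolic convex cocompact group is Anosov \cite[Thm. 1.15]{DGK1}. Naively convex cocompact subgroups that are not convex cocompact are known \cite[Ex. 1.21]{Z}, including strongly irreducible ones \cite[Thm. 1.18]{DGK2}. We show that the two notions differ for abstract hyperbolic groups.

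\begin{maintheorem}\label{main:convex}
The groups of Theorem \ref{main} are isomorphic to strongly irreducible, naively convex cocompact subgroups of $\mathsf{PGL}_{152}(\R)$. They are not isomorphic to convex cocompact subgroups of $\mathsf{PGL}_d(\R)$ for any $d$.
\end{maintheorem}

Restriction of scalars gives examples over the integers:

\begin{maincor}\label{cor}
The group $\mathsf{SL}_{72}(\Z)$ contains an undistorted torsion-free hyperbolic subgroup that has no Anosov representation and is not discrete in any product of rank 1 Lie groups.
\end{maincor}

We add three remarks.
\begin{enumerate}[label=(\alph*)]
\item Divergence passes to subgroups. Hence the groups of Theorem \ref{main} do not embed in any Anosov, relatively Anosov or transverse group, even as distorted subgroups.
\item As in \cite{Kap,CST,TT}, the obstruction comes from Corlette's superrigidity theorem. There it rules out faithful representations, or discrete ones into rank 1 groups. Here a discrete and undistorted representation exists, and superrigidity shows that it cannot be improved.
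\item Question 1.1 of \cite{DT} also asks for a linear hyperbolic group with no discrete and faithful representation. Our groups are discrete, so we do not address that part. We have not optimized the dimensions.
\end{enumerate}

\subsection*{Outline}
We work in a uniform lattice of $\G=\Sp(7,2)$ and fix an element $t$ whose two largest quaternionic eigenvalues are equal. Section \ref{sec:2} constructs a $t$-periodic configuration of rational subgroups isomorphic to $\Sp(3,1)$, overlapping in copies of $\Sp(2,1)$. The overlaps are numerous enough to recover $\G$, but the configuration is close to one of rank 1.

In Section \ref{sec:3} we translate this configuration by a deep congruence subgroup, and show that the result looks locally like a part of the original. The group $\Gamma$ is the stabilizer of a connected component. The use of deep finite-index subgroups follows the virtual combination theorems of \cite{BC,DT}, and the congruence argument is in the spirit of \cite{BHW,Ham}. Those combination theorems do not apply here, since $\Gamma$ is not Anosov. In Section \ref{sec:4} we prove directly that $\Gamma$ is hyperbolic and undistorted, by a local-to-global argument that needs a singular value gap only on some parts of a path.

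In Section \ref{sec:5} we take any representation of $\Gamma$. Superrigidity gives a representation of each copy of $\Sp(3,1)$, and a lemma of Curtis--Tits type glues these into a representation of $\G$. The element $t$ then prevents divergence, which proves Theorem \ref{main}. Section \ref{sec:6} contains the proof of Theorem \ref{main:convex}.

\section{A periodic configuration of lines}\label{sec:2}

\subsection{The ambient lattice}
Let $K\subset\R$ be a totally real number field other than $\Q$, and let $D$ be a totally definite quaternion algebra over $K$, with an $\cO_K$-order $\cO_D$. Let $\alpha\in\cO_K$ be positive, with all its other conjugates negative. Give $E=K^2$ the form $x^2-\alpha y^2$ and $F=K^3$ the sum of squares. Put
\[
V_0=F\perp E\perp E,\qquad V=D^2\perp(V_0\otimes_KD),
\]
and let $\pr:V_0\to F$ be the projection. Let $h$ be the Hermitian form on $V$ that is standard on $D^2$ and extends the form of $V_0$. It has signature $(7,2)$ on $V_\R=V\otimes_K\R=\HH^9$. Its other conjugates are positive definite, so $h$ is anisotropic on $V$. The group $\Lambda=\G\cap\GL_9(\cO_D)$ is a uniform lattice in $\G=\Sp(V_\R)$.

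\begin{lemma}\label{lem:lattice}
Let $p\ge7$ and $q\ge2$. Every uniform lattice in $\Sp(p,q)$ contains a finite-index subgroup of some $\Lambda$ as above, inside a standard copy of $\Sp(7,2)$.
\end{lemma}

\begin{proof}
By Margulis' arithmeticity theorem and the classification of groups of type $C$ (see \cite[Ch. 18]{WM}), the lattice is commensurable with the integral isometry group of a Hermitian form over a totally definite quaternion algebra $D$ over a totally real field $K$. The form has signature $(p,q)$ at one place and is positive definite at the others. Since the lattice is uniform, $K\ne\Q$. Every totally positive element of $K$ is a reduced norm from $D$, by the Hasse--Schilling--Maass theorem. So the form has a diagonalization with entries $1$ and $-\alpha$, and $h$ is an orthogonal summand.
\end{proof}

Choose $t_0\in\mathsf{SO}(E)\cap\GL_2(\cO_K)$ with eigenvalues $\lambda^{\pm1}$, where $\lambda>1$. Let $t\in\Lambda$ act by $t_0$ on both copies of $E$, and trivially on $D^2$ and $F$.

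Replacing $-\alpha$ by $\alpha$ in $h$ gives a Euclidean norm $|\cdot|$ on $V_\R$. We write $\|g\|=\sigma_1(g)\ge\sigma_2(g)\ge\cdots$ for the quaternionic singular values of $g\in\G$. Then $\|g^{-1}\|=\|g\|$ and $\|t^m\|=\lambda^{|m|}$. The left-invariant pseudometric
\[
\dist(g,g')=\log\|g^{-1}g'\|
\]
is quasi-isometric to the distance in the symmetric space of $\G$.

Put $U=D^2\otimes_K\R$. For a subspace $S\subset V_0$, let $W_S=U\perp(S\otimes_K\HH)$. If $S$ is nondegenerate, let $\LL_S=\Sp(W_S)<\G$. This is the pointwise stabilizer of $S^\perp\subset V_0$. A nondegenerate subspace is \emph{Lorentzian} if its negative index is one. A \emph{point} is a one-dimensional Lorentzian $K$-subspace of $V_0$, and a \emph{line} is a two-dimensional one. For a point $v$ and a line $\ell$, we have $\LL_v\cong\Sp(2,1)$ and $\LL_\ell\cong\Sp(3,1)$, and $\Lambda$ meets both groups in uniform lattices.

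The goal of this section is the following.

\begin{proposition}\label{prop:config}
There are a finite set $\cL$ of lines, an integer $n_0\ge1$ and a constant $c>0$ with the following properties.
\begin{enumerate}
\item The map $\pr$ is injective on each $\ell\in\cL$. The lines $t^n\ell$, for $n\in\Z$ and $\ell\in\cL$, are distinct. If $\ell,\ell'\in\cL$ and $|n|>n_0$, then $\ell\cap t^n\ell'=0$.
\item For $\ell,\ell'\in\cL$ and $n\in\Z$, the lines $\ell$ and $t^n\ell'$ are either
\begin{itemize}
\item \emph{adjacent}: $\ell\cap t^n\ell'$ contains a point and $\ell+t^n\ell'$ is Lorentzian; or
\item \emph{transverse}: $|h(\eta,t^n\eta')|\ge c\lambda^{|n|}|\eta||\eta'|$ for all null $\eta\in W_\ell$ and $\eta'\in W_{\ell'}$.
\end{itemize}
\item There are points $b_1,\dots,b_7$ spanning $V_0$ such that $\cL$ can be listed starting with the lines $b_i+b_j$, each later line containing two distinct points that lie on earlier lines.
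\item There are points $y_1,\dots,y_7$ spanning $V_0$ such that each $y_j$ and each $t^{-1}y_j$ lies on a line of $\cL$.
\end{enumerate}
\end{proposition}

For $z,\epsilon\in\Q$, define $A_{z,\epsilon}(f,e,e')=(f,e-ze',\epsilon e')$ on $V_0$, and extend it to $V$ by the identity on $D^2$. This map commutes with $t$, and $\pr\circ A_{z,\epsilon}=\pr$. Let $h_{z,\epsilon}$ be the pullback of $h$ by $A_{z,\epsilon}$. It suffices to prove the proposition for one form $h_{z,\epsilon}$ with $\epsilon\ne0$, and then apply $A_{z,\epsilon}$ to the configuration. The radical of $h_{z,0}$ is spanned by $R_z=\{(0,ze',e'):e'\in E\}$, and the quotient by the radical is Lorentzian.

\subsection{Step 1: Choosing the incidences}
Let $\mathcal C$ be a component of the set of $h_{0,0}$-negative vectors in $V_0\otimes\R$. It is a $t$-invariant open convex cone. Take $a\in\mathcal C\cap V_0$. The segment from $a$ to $t^{-1}a$ lies in the interior of a closed simplicial cone $\Delta$ spanned by a basis $b_1,\dots,b_7$ contained in $\mathcal C$. After a perturbation, the $b_i$ lie in $V_0$, any three have independent images in $F$, and any two have independent images in $V_0/F$. Choose a basis $y_1,\dots,y_7$ of $V_0$ close to $a$, so that $y_j,t^{-1}y_j\in\Delta$ and $\pr(y_j)\ne0$.

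We build a list of two-dimensional subspaces $\ell\subset V_0$, each spanned by vectors of $\Delta$, such that
\begin{equation}\label{eq:generic}
\ell\cap F=0,\qquad \dim\pr(\ell)=2,\qquad\text{the planes }\pr(\ell)\text{ are distinct}.
\end{equation}
Start with the spans of the pairs $b_i,b_j$. We claim that any $y\in\Delta\cap V_0$ with $\pr(y)\ne0$ can be made to lie on a member of the list by appending finitely many members. Each new member will contain two independent vectors of $\Delta$ lying on earlier members, and its image in $F$ will avoid any prescribed finite set of planes.

We use induction on the number $k$ of generators of the smallest face of $\Delta$ containing $y$. For $k\le2$ there is nothing to do. For $k\ge3$, the span of this face maps onto $F$, and its image in $V_0/F$ has dimension at least two. Also $y\notin F$. So a generic two-dimensional subspace $\ell\ni y$ of this span satisfies \eqref{eq:generic} and avoids the prescribed planes. The cone $\ell\cap\Delta$ is spanned by two vectors $y',y''\in V_0$ lying in smaller faces, and their images in $F$ are nonzero. Apply the induction hypothesis to $y'$ and then to $y''$, adding $\pr(\ell)$ to the planes to be avoided. Then append $\ell$. This proves the claim.

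Apply the claim to all $y_j$ and $t^{-1}y_j$, and call the resulting list $\cL$. Each $\ell\in\cL$ contains a negative vector and meets $R_0$ trivially, so it is Lorentzian for $h_{0,0}$. For small $(z,\epsilon)$ it is Lorentzian for $h_{z,\epsilon}$, and the finitely many vectors used above remain negative. Thus (3) and (4) hold.

We check (1). Since $\pr\circ t=\pr$, a vector of $\ell\cap t^n\ell$ is fixed by $t^n$. For $n\ne0$ it therefore lies in $F$, and is zero. If $\ell\ne\ell'$, then up to a common scalar there is only one pair of nonzero vectors $x\in\ell$, $x'\in\ell'$ with $\pr(x)=\pr(x')$. Since $x'\notin F$, the equation $x=t^nx'$ holds for at most one $n$. This gives (1) for all large $n_0$.

\subsection{Step 2: Choosing the form}
Write $\eta=\eta^++\eta^0+\eta^-$ for the decomposition of $\eta\in V_\R$ into eigenvectors of $t$. Then
\begin{equation}\label{eq:expand}
h_{z,\epsilon}(\eta,t^n\eta')=\lambda^nh_{z,\epsilon}(\eta^-,\eta'^+)+h(\eta^0,\eta'^0)+\lambda^{-n}h_{z,\epsilon}(\eta^+,\eta'^-).
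\end{equation}
Let $\phi_z^\pm(\eta)\in\HH$ be the coordinates of the component $e-ze'$ of $\eta$ along the two eigenlines of $t_0$. We normalize them so that $h_{z,0}(\eta^-,\eta'^+)=\overline{\phi_z^-(\eta)}\phi^+_z(\eta')$. The map $\eta\mapsto\eta^0$ is injective on $W_\ell$, and $h$ is positive definite on the fixed space of $t$. Hence
\begin{equation}\label{eq:nonzero}
\phi_z^+(\eta)\ne0\ \text{ and }\ \phi^-_z(\eta)\ne0\quad\text{for every nonzero $h_{z,0}$-null }\eta\in W_\ell.
\end{equation}
By \eqref{eq:expand}, \eqref{eq:nonzero} and compactness, we can enlarge $n_0$ so that $\ell$ and $t^n\ell'$ are transverse, with a uniform constant, for all $|n|>n_0$ and all $(z,\epsilon)$ near $(0,0)$. Only finitely many pairs remain.

Suppose first that $\ell\ne\ell'$, and put $\Sigma=\ell+t^n\ell'$. Since $\pr(\Sigma)=F$, the space $\Sigma\cap(E\oplus E)$ has dimension at most one. The spaces $R_z$ intersect pairwise trivially, so at most one of them meets $\Sigma$. Fix a small $z$ for which $R_z$ meets none of these finitely many $\Sigma$. Then each $W_\Sigma$ is Lorentzian for $h_{z,0}$, and hence for $h_{z,\epsilon}$ when $\epsilon\ne0$ is small. If $\ell\cap t^n\ell'$ contains a negative vector, the lines are adjacent. Otherwise $W_\ell\cap W_{t^n\ell'}$ is positive definite, by anisotropy. In a Lorentzian space, null vectors are orthogonal only if they are proportional. So in this case the lines are transverse.

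Finally, suppose that $\ell=\ell'$. For $n=0$ the lines are adjacent, so let $n\ne0$. Suppose that $h_{z,0}(\eta,t^n\eta')=0$ for nonzero $h_{z,0}$-null vectors $\eta,\eta'\in W_\ell$. After rescaling, $\eta$ and $t^n\eta'$ agree modulo the radical. Then $\eta^0=\eta'^0$, so $\eta=\eta'$, and $\phi_z^+(\eta)=\lambda^n\phi_z^+(\eta)$. This contradicts \eqref{eq:nonzero}. So the lines are transverse for $h_{z,0}$, and remain so for small $\epsilon$. This proves Proposition \ref{prop:config}.\qed

\section{Congruence translates of the configuration}\label{sec:3}

Consider the graph with vertex set $\G\times\cL$ and edges of two kinds:
\begin{itemize}
\item from $(x,\ell)$ to $(xs,\ell)$, for $s\in\LL_\ell$ with $\|s\|\le2$;
\item from $(x,\ell)$ to $(xt^m,\ell')$, for $|m|\le n_0$ and $\ell'\in\cL$.
\end{itemize}
The \emph{exponent} of an edge is $0$ in the first case and $m$ in the second. The group $\G$ acts on this graph on the left. A \emph{piece} is a set of vertices $x\LL_\ell\times\{\ell\}$. We apply $\dist$ to vertices through their first coordinate. Adjacent vertices are a bounded distance apart. By the Cartan decomposition of $\LL_\ell$, the graph metric on a piece is quasi-isometric to $\dist$.

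The \emph{model} $\cG_0$ is the subgraph spanned by the pieces $t^n\LL_\ell\times\{\ell\}$. It is connected. We call $n$ the \emph{index} of such a piece.

For $N\ge1$, let $\fq_N\subset\cO_K$ be the ideal generated by the entries of $t^N-1$. Let $\Lambda(N)$ be the principal congruence subgroup of $\Lambda$ of level $\fq_N$, and put $\Lambda_N=\Lambda(N)\langle t\rangle$. Let $\cG_N\supset\cG_0$ be the subgraph spanned by the pieces $\gamma\LL_\ell\times\{\ell\}$ with $\gamma\in\Lambda_N$. The goal of this section is to show that $\cG_N$ is locally a part of the model.

\begin{proposition}\label{prop:local}
For every $R>0$ there is $N$ with the following property. If finitely many pieces of $\cG_N$ are pairwise within distance $R$, then they are all contained in $g\cG_0$ for a single $g\in\G$.
\end{proposition}

\subsection{Separating double cosets}
For each $\ell\in\cL$, fix a basis of $\ell^\perp\subset V_0$ with coordinates in $\cO_K$. Given $\ell,\ell'\in\cL$ and $g\in\G$, let $\Gr(g)$ be the matrix with entries $h(\nu,g\nu')$, where $\nu$ and $\nu'$ run over the bases of $\ell^\perp$ and $\ell'^\perp$. It depends only on the double coset $\LL_\ell g\LL_{\ell'}$. Put $K'=K(\lambda)$.

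\begin{lemma}\label{lem:f}
There is an $\cO_{K'}$-linear combination $f(g)$ of the reduced traces of the entries of $\Gr(g)$ such that $f(t^m)=c_0+c_1\lambda^m$ for all $m$, with $c_1\ne0$.
\end{lemma}

\begin{proof}
Work over $K'$, and let $E^+$ be the $\lambda$-eigenspace of $t$ in $V_0$. The space $\ell'^\perp\cap(F\oplus E^+)$ has dimension at least three. It is not $F$, because $\pr(\ell')\ne0$. So it contains a vector $\nu'$ with $\nu'^+\ne0$. Since $\pr$ is injective on $\ell$, we have $\nu'^+\notin\ell$. Hence $h(\nu,\nu'^+)\ne0$ for some $\nu\in\ell^\perp$. Take $f(g)$ to be a suitable integer multiple of the reduced trace of $h(\nu,g\nu')$.
\end{proof}

In particular, the double cosets $\LL_\ell t^m\LL_{\ell'}$ are distinct for distinct $m$. So the index of a piece of $\cG_0$ is well defined, and \emph{an edge of $\cG_0$ of exponent $m$ changes the index by $m$}.

\begin{lemma}\label{lem:sep}
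For every $R>0$ there are $M$ and $N$ with the following properties.
\begin{enumerate}
\item If $\gamma\in\Lambda_N$ and $\dist(\LL_\ell,\gamma\LL_{\ell'})\le R$, then $\gamma\in\Lambda(N)t^m$ and $\Gr(\gamma)=\Gr(t^m)$ for some $|m|\le M$.
\item We have $t^j\notin\Lambda(N)$ for $0<|j|\le3M$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\gamma$ as in (1), the entries of $\Gr(\gamma)$ lie in $\cO_D$. They are bounded in terms of $R$ at the identity place, and bounded by compactness at the other places. So $\Gr(\gamma)$ lies in a finite set that depends on $R$ but not on $N$.

The conjugates of $\lambda$ other than $\lambda^{\pm1}$ have modulus $1$ and are different from $1$. There are arbitrarily large $N$ for which their $(N-1)$-st powers are all close to $1$, and we consider only such $N$. Then $|\mathrm N_{K'/\Q}(\lambda^N-1)|$ is bounded below by a constant times $\lambda^N$. On $V_0$ we have $t^N-1=(\lambda^N-1)(\pi^+-\lambda^{-N}\pi^-)$, where $\pi^\pm$ are the eigenprojections of $t$. So a fixed nonzero integer multiplies $\fq_N$ into $(\lambda^N-1)\cO_{K'}$. Therefore there is $c'>0$, independent of $N$, such that
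\begin{equation}\label{eq:norm}
|\mathrm N_{K'/\Q}(x)|\ge c'\lambda^N\qquad\text{for all nonzero }x\in\fq_N\cO_{K'}.
\end{equation}

Since $t^N\in\Lambda(N)$, we have $\gamma\in\Lambda(N)t^m$ for some $|m|\le N/2$. Then $\Gr(\gamma)\equiv\Gr(t^m)$ modulo $\fq_N$, and so $f(\gamma)-c_0-c_1\lambda^m\in\fq_N\cO_{K'}$. The norm of this number is $O(\lambda^{|m|})$, with a constant depending only on $R$. By \eqref{eq:norm}, the number vanishes when $N$ is large. Thus $\lambda^m$ lies in a finite set, and $|m|\le M$ for some $M$ depending only on $R$.

Now the matrices $\Gr(\gamma)-\Gr(t^m)$, and the matrices $t^j-1$ with $|j|\le3M$, lie in a finite set that is independent of $N$. By \eqref{eq:norm}, for large $N$ no nonzero member of this set is divisible by $\fq_N$. This gives both assertions.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}
Take $M$ and $N$ from Lemma \ref{lem:sep}. Let the pieces be $\gamma_i\LL_{\ell_i}\times\{\ell_i\}$, for $0\le i\le k$, and let $m_{ij}$ be the integer that the lemma assigns to $\gamma_i^{-1}\gamma_j$. Put $n(i)=m_{0i}$. By part (2) of the lemma, $m_{ij}=n(j)-n(i)$. Hence
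\[
h(\gamma_i\nu,\gamma_j\nu')=h(t^{n(i)}\nu,t^{n(j)}\nu')\qquad\text{for all }\nu\in\ell_i^\perp,\ \nu'\in\ell_j^\perp.
\]
If a $D$-linear combination of the vectors $t^{n(i)}\nu$ vanishes, then the same combination of the vectors $\gamma_i\nu$ is null. It therefore vanishes too, since $h$ is anisotropic. So $t^{n(i)}\nu\mapsto\gamma_i\nu$ defines an isometry between two subspaces of $V$. By Witt's theorem, it extends to some $g\in\G$. Then $\gamma_i^{-1}gt^{n(i)}$ fixes $\ell_i^\perp$ pointwise, so $\gamma_i\LL_{\ell_i}=gt^{n(i)}\LL_{\ell_i}$ for every $i$.\qed

\section{Hyperbolicity and undistortion}\label{sec:4}

The main result of this section is the following.

\begin{theorem}\label{thm:geometry}
There is $N$ such that the component $\cG$ of $\cG_N$ containing $\cG_0$ is a hyperbolic graph. Moreover, there is $C$ such that every geodesic $x_0,\dots,x_k$ in $\cG$ satisfies, for $0\le j\le k$,
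\begin{equation}\label{eq:additive}
\dist(x_0,x_k)\ge k/C-C,\qquad \dist(x_0,x_k)\ge\dist(x_0,x_j)+\dist(x_j,x_k)-C.
\end{equation}
\end{theorem}

\subsection{Step 1: The geometry of the model}
Let $S\subset V_0$ be Lorentzian. On $\LL_S$, the function $\dist$ agrees up to a bounded error with the distance between orbit points in the quaternionic hyperbolic space of $W_S$. By the Cartan decomposition, for each $l\in\LL_S$ there are null vectors $\eta,\zeta\in W_S$, with norms bounded above and below, such that for all $w\in V_\R$,
\begin{equation}\label{eq:rankone}
lw=\|l\|\,\eta\,h(\zeta,w)+O(|w|),\qquad l^{-1}w=\|l\|\,\zeta\,h(\eta,w)+O(|w|).
\end{equation}
In particular, $\sigma_2(l)$ is bounded. Only finitely many $S$ will occur, so all implied constants are uniform.

\begin{lemma}\label{lem:model}
There is $C$ such that the following hold.
\begin{enumerate}
\item If $x,x'$ lie in pieces of $\cG_0$ whose indices differ by at most $n_0$, then $\sigma_2(x^{-1}x')\le C$.
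\item The pseudometric $\dist$ on the vertices of $\cG_0$ is Gromov hyperbolic.
\item In the subgraph spanned by any collection of pieces of $\cG_0$, two vertices $x,x'$ of the same component are joined by a path of length at most $C\dist(x,x')+C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x=t^nl$ and $x'=t^{n'}l'$, with $l\in\LL_\ell$ and $l'\in\LL_{\ell'}$. Put $m=n'-n$, so that $x^{-1}x'=l^{-1}t^ml'$. There are two cases.

If $\ell$ and $t^m\ell'$ are adjacent, then $|m|\le n_0$. The elements $l$ and $l''=t^ml't^{-m}$ both lie in the rank 1 group $\LL_\Sigma$, where $\Sigma=\ell+t^m\ell'$, and $x^{-1}x'=l^{-1}l''t^m$.

If they are transverse, then \eqref{eq:rankone} gives constants $c_2,C_2>0$ with
\[
\|l^{-1}t^ml'\|\ge\lambda^{|m|}\big(c_2\|l\|\|l'\|-C_2\|l\|-C_2\|l'\|\big).
\]
We may multiply $l$ and $l'$ on the right by bounded elements of $\LL_\ell$ and $\LL_{\ell'}$, and so assume that their norms exceed any given constant. Thus
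\begin{equation}\label{eq:transverse}
\dist(x,x')=\log\|l\|+|m|\log\lambda+\log\|l'\|+O(1).
\end{equation}

\smallskip\noindent(1) In the adjacent case, apply \eqref{eq:rankone} in $\LL_\Sigma$. In the transverse case, $\sigma_1\sigma_2$ is submultiplicative and $m$ is bounded, so $\sigma_1\sigma_2(x^{-1}x')=O(\|l\|\|l'\|)$. Now use \eqref{eq:transverse}.

\smallskip\noindent(2) We have $\dist(1,x)=|n|\log\lambda+\log\|l\|+O(1)$. This is trivial for $|n|\le n_0$, and is a case of \eqref{eq:transverse} otherwise. Let $c_x$ be the path that goes from $1$ to $t^n$ through powers of $t$, and then follows $t^n$ times a geodesic from $1$ to $l$ in the hyperbolic space of $W_\ell$. Parametrize it by length, up to a bounded error. Then
\[
\dist(c_x(u),x)\le\dist(1,x)-u+O(1)\qquad\text{for }0\le u\le\dist(1,x).
\]

Let $(\cdot|\cdot)$ be the Gromov product based at $1$. We claim that $\dist(c_x(u),c_{x'}(u))=O(1)$ whenever $u\le(x|x')$. In the transverse case this holds because $(x|x')=(t^n|t^{n'})+O(1)$, by \eqref{eq:transverse}. In the adjacent case, the two paths stay close until they reach $t^n$, and $(x|x')=|n|\log\lambda+(l|l'')+O(1)$. The claim then follows from the thinness of triangles in the hyperbolic space of $W_\Sigma$.

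For three vertices $x,x',x''$, let $u=\min\{(x|x'),(x'|x'')\}$. By the claim, $c_x(u)$ and $c_{x''}(u)$ are a bounded distance apart. Hence $\dist(x,x'')\le\dist(1,x)+\dist(1,x'')-2u+O(1)$, that is, $(x|x'')\ge u-O(1)$.

\smallskip\noindent(3) Consider the transverse case. An edge changes the index by at most $n_0$, so consecutive indices occurring in the component differ by at most $n_0$. We can therefore go from $x$ to $t^n$ inside its piece, then to $t^{n'}$ in at most $|m|+1$ edges through vertices of the form $(t^j,\ell'')$, and then to $x'$. By \eqref{eq:transverse}, this path is short enough.

In the adjacent case we may assume that the two pieces differ, so that $v=\ell\cap t^m\ell'$ is a point. Write $W_\ell=W_v\perp e\HH$ and $W_{t^m\ell'}=W_v\perp e'\HH$, with unit vectors $e,e'$. Since $\Sigma$ is Lorentzian, $|h(e,e')|<1$. So the two corresponding hyperbolic subspaces meet at a nonzero angle, and any point close to both is close to their intersection. A geodesic from one subspace to the other stays near their union, so it passes near the intersection. Hence there is $s\in\LL_v$ with
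\[
\dist(l,s)+\dist(s,l'')\le\dist(x,x')+O(1).
\]
Go from $x$ to $t^ns$ inside its piece, take the edge to $t^nst^m$, and continue to $x'$.
\end{proof}

A Gromov hyperbolic metric space embeds isometrically in a geodesic one \cite[Thm. 4.1]{BS}. So we may use the local-to-global principle and the Morse lemma for quasi-geodesics \cite[Ch. 3]{CDP}. Together with Lemma \ref{lem:model} (2) and (3), they give the following.

\begin{lemma}\label{lem:morse}
There are $T_0$ and $C_0$ with the following property. Let $x_0,\dots,x_k$ be a path in $\cG_0$. Suppose that each subpath with at most $T_0$ edges is a geodesic in the subgraph spanned by the pieces which that subpath visits. Then the path satisfies \eqref{eq:additive} with $C=C_0$.
\end{lemma}

\subsection{Step 2: Products of matrices}
We need a form of the avalanche principle of Goldstein--Schlag \cite{GS} in which only every second factor has a gap.

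\begin{lemma}\label{lem:product}
Let $0<\kappa\le1$ and $r\ge1$. Let $\beta_1,\dots,\beta_r,\tau_0,\dots,\tau_r\in\G$, and put $\beta_0=\beta_{r+1}=1$. Suppose that
\[
\sigma_2(\beta_i)\le\tfrac{\kappa^2}{32}\|\beta_i\|\quad(1\le i\le r),\qquad
\|\beta_i\tau_i\beta_{i+1}\|\ge\kappa\|\beta_i\|\|\tau_i\|\|\beta_{i+1}\|\quad(0\le i\le r).
\]
Write $\Pi=\tau_0\beta_1\tau_1\cdots\beta_r\tau_r=P_i\tau_iQ_i$, where $P_i$ is the product of the factors before $\tau_i$. Then
\[
\|\Pi\|\ge(\kappa/2)^{r+1}\prod_i\|\beta_i\|\prod_i\|\tau_i\|,\qquad
\|\Pi\|\ge(\kappa/2)\|P_i\|\|\tau_i\|\|Q_i\|\quad(0\le i\le r).
\]
\end{lemma}

\begin{proof}
Rescale all factors to have norm $1$. For $1\le i\le r$, write $\beta_i=u_iv_i^*+E_i$, with unit vectors $u_i,v_i$ and $\|E_i\|\le\kappa^2/32$. The hypothesis gives $|v_i^*\tau_iu_{i+1}|\ge3\kappa/4$ for $1\le i<r$. Likewise, $|\tau_0u_1|$ and $|v_r^*\tau_r|$ are at least $3\kappa/4$.

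Call a matrix $P$ \emph{right $i$-adapted} if $\|P-wv_i^*\|\le\frac\kappa{16}\|P\|$ for some vector $w$. Call $Q$ \emph{left $i$-adapted} if $\|Q-u_iw^*\|\le\frac{\kappa}{16}\|Q\|$ for some $w$. If $P$ is right $i$-adapted and $Q$ is left $(i+1)$-adapted, then
\begin{equation}\label{eq:step}
\|P\tau_iQ\|\ge\Big(\big(\tfrac{15}{16}\big)^2\,\tfrac{3\kappa}4-3\cdot\tfrac{\kappa}{20}\Big)\|P\|\|Q\|\ge\tfrac\kappa2\|P\|\|Q\|.
\end{equation}
The same bound holds for $i=0$ and $P=1$, and for $i=r$ and $Q=1$.

We show by induction on $i\ge0$ that $\|P_{i+1}\|\ge\frac\kappa2\|P_i\|$ and that $P_{i+1}$ is right $(i+1)$-adapted. The inequality is \eqref{eq:step} with $P=P_i$ and $Q=\beta_{i+1}$. It implies that
\[
\|P_{i+1}-(P_i\tau_iu_{i+1})v_{i+1}^*\|\le\tfrac{\kappa^2}{32}\|P_i\|\le\tfrac\kappa{16}\|P_{i+1}\|,
\]
which completes the induction. By symmetry, $Q_i$ is left $(i+1)$-adapted for $i<r$. Both conclusions now follow from \eqref{eq:step}.
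\end{proof}

\subsection{Proof of Theorem \ref{thm:geometry}}
Put $\kappa=e^{-2C_0}$. Let $T\ge T_0$ be a large integer, to be specified in terms of the model alone. Choose $R$ so that any path with $2T$ edges has diameter at most $R$ for $\dist$. Then take $N$ from Proposition \ref{prop:local}.

Consider a path in $\cG_N$ all of whose subpaths with at most $2T$ edges are geodesics. We prove \eqref{eq:additive} for this path. At the cost of enlarging $C$, we may assume that $k$ and $j$ are multiples of $T$. Cut the path into \emph{blocks} of $T$ edges. By Proposition \ref{prop:local}, any two consecutive blocks lie in a common translate of $\cG_0$.

Call a block \emph{narrow} if the partial sums of its exponents lie in an interval of length $n_0$, and \emph{wide} otherwise. Thus a block is narrow exactly when, in any translate of $\cG_0$ containing it, the indices of its pieces differ by at most $n_0$.

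We claim that \emph{a string of consecutive blocks, all wide except possibly the first and the last, lies in one translate of $\cG_0$.} It suffices to show that if a wide block lies in both $g\cG_0$ and $g'\cG_0$, then $g\cG_0=g'\cG_0$. Replace $g'$ by some $g't^n$, so that the first piece of the block has the same index in both translates. The exponents determine the other indices, so these agree too. Hence $g^{-1}g'$ preserves two pieces of $\cG_0$ whose indices $n,n'$ differ by more than $n_0$. That is, $g^{-1}g'\in\LL_{t^n\ell}\cap\LL_{t^{n'}\ell'}$ for some $\ell,\ell'\in\cL$. By Proposition \ref{prop:config} (1), the lines $t^n\ell$ and $t^{n'}\ell'$ meet trivially. Their orthogonal complements span $V_0$, so $g^{-1}g'\in\Sp(U)$. This group commutes with $t$ and lies in every $\LL_\ell$. It therefore preserves $\cG_0$, and the claim follows.

A geodesic of $\cG_N$ is also a geodesic in the subgraph spanned by the pieces it visits. So Lemma \ref{lem:morse} applies to each string as in the claim, and to its subpaths. If there is no narrow block, we are done. Otherwise write
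\[
x_0^{-1}x_k=\tau_0\beta_1\tau_1\cdots\beta_r\tau_r,
\]
where the $\beta_i$ are the increments along the narrow blocks, and the $\tau_i$ are the increments along the intervening strings of wide blocks, which may be empty. Lemma \ref{lem:morse} gives
\[
\|\beta_i\tau_i\beta_{i+1}\|\ge\kappa\|\beta_i\|\|\tau_i\|\|\beta_{i+1}\|,\qquad\log\|\beta_i\|\ge T/C_0-C_0.
\]
By Lemma \ref{lem:model} (1), $\sigma_2(\beta_i)$ is bounded independently of $T$. So Lemma \ref{lem:product} applies when $T$ is large. Its first conclusion gives
\[
\dist(x_0,x_k)\ge k/C_0-(2r+1)C_0-(r+1)\log(2/\kappa).
\]
Since $r\le k/T$, for large $T$ the right side is at least $k/(2C_0)$ minus a constant.

The vertex $x_j$ splits some $\tau_i$ as $\tau'\tau''$, where either factor may be trivial. By Lemma \ref{lem:morse}, $\|\tau_i\|\ge e^{-C_0}\|\tau'\|\|\tau''\|$. The second conclusion of Lemma \ref{lem:product} then gives the second inequality in \eqref{eq:additive}.

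It remains to prove hyperbolicity. By what we have shown, every sufficiently long closed path in $\cG$ has a subpath with at most $2T$ edges that is not a geodesic. It can therefore be shortened across a loop of length less than $4T$. Thus $\cG$ satisfies a linear isoperimetric inequality, and is hyperbolic \cite[Thm. III.H.2.9]{BH}.\qed

\medskip
From now on, fix $N$ as in Theorem \ref{thm:geometry}, and let $\Gamma$ be the stabilizer of $\cG$ in $\Lambda_N$.

\begin{proposition}\label{prop:Gamma}
The group $\Gamma$ acts properly and coboundedly on $\cG$. It is hyperbolic and quasi-isometrically embedded in $\G$. It contains $t$, and it contains a lattice of $\LL_\ell$ for every $\ell\in\langle t\rangle\cL$.
\end{proposition}

\begin{proof}
The element $t$ preserves $\cG_0$, and $\Lambda(N)\cap\LL_\ell$ preserves a piece of $\cG_0$. So both lie in $\Gamma$. Since $\Lambda(N)\cap\LL_\ell$ is cocompact in $\LL_\ell$, every vertex of $\cG$ is within bounded graph distance of a vertex $(\gamma,\ell)$ with $\gamma\in\Lambda_N$. Such a $\gamma$ maps $(1,\ell)$ into $\cG$, and so belongs to $\Gamma$. Hence the action is cobounded. It is metrically proper because $\Lambda$ is discrete. Now apply the Milnor--\v Svarc lemma and Theorem \ref{thm:geometry}.
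\end{proof}

\section{Representations of $\Gamma$}\label{sec:5}

We use superrigidity in the following form.

\begin{theorem}[Corlette \cite{Cor}; see {\cite[Thm. 3.7]{FH}} and \cite{CST}]\label{thm:corlette}
Let $\Delta$ be a lattice in $\Sp(n,1)$, $n\ge2$, and let $\rho:\Delta\to\GL_d(\R)$ be a representation. There are a continuous representation $\hat\rho:\Sp(n,1)\to\GL_d(\R)$ and a representation $\rho_0:\Delta\to\GL_d(\R)$ with relatively compact image such that their images commute and $\rho(\gamma)=\hat\rho(\gamma)\rho_0(\gamma)$ for all $\gamma\in\Delta$.
\end{theorem}

Fix a finite-index subgroup $\Gamma'<\Gamma$ and a representation $\rho:\Gamma'\to\GL_d(\R)$. For each line $\ell\in\langle t\rangle\cL$, let $\rho_\ell:\LL_\ell\to\GL_d(\R)$ be the continuous representation obtained from the restriction of $\rho$ to $\Gamma'\cap\LL_\ell$. The main result of this section is that these representations fit together.

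\begin{theorem}\label{thm:rigid}
There is a continuous representation $\Phi:\G\to\GL_d(\R)$ that restricts to $\rho_\ell$ for every $\ell\in\langle t\rangle\cL$. If $t^k\in\Gamma'$, then $\Phi(t^k)^{-1}\rho(t^k)$ commutes with $\Phi(\G)$.
\end{theorem}

\subsection{A lemma of Curtis--Tits type}
For a complex symplectic space $(W,\omega)$, we identify $\mathfrak{sp}(W)$ with $\Sym^2W$. The bracket is
\[
[ab,cd]=\omega(a,c)\,bd+\omega(a,d)\,bc+\omega(b,c)\,ad+\omega(b,d)\,ac.
\]
Suppose that $W=U\perp Z$. For $u',u''\in U$ with $\omega(u',u'')=1$, and $z',z''\in Z$, we have
\begin{equation}\label{eq:bracket}
[u'z',u''z'']=z'z''+\omega(z',z'')\,u'u''.
\end{equation}
In particular, if $U\ne0$, then $\Sym^2U$ and $UZ$ generate $\Sym^2W$.

\begin{lemma}\label{lem:CT}
Let $W=U\perp Z$, where $\dim U\ge4$ and $Z=Z_1\oplus\cdots\oplus Z_k$. Let $\varphi$ be a linear map from $\Sym^2W$ to a Lie algebra. If $\varphi$ is a homomorphism on each $\Sym^2(U\oplus Z_i\oplus Z_j)$, then it is a homomorphism.
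\end{lemma}

\begin{proof}
By the Jacobi identity, the elements $X$ such that $\varphi[X,Y]=[\varphi X,\varphi Y]$ for all $Y$ form a subalgebra. By hypothesis, it contains $\Sym^2U$. So it suffices to treat $X=uz$, with $u\in U$ and $z\in Z_i$. For this $X$, the identity holds by hypothesis when $Y\in\Sym^2U+UZ$.

Choose $u',u''\in U$ orthogonal to $u$, with $\omega(u',u'')=1$. By \eqref{eq:bracket}, it remains to treat $Y=[Y',Y'']$, where $Y'=u'z'$ and $Y''=u''z''$. The brackets $[X,Y']$ and $[X,Y'']$ lie in $\Sym^2U$. Hence
\begin{align*}
\varphi[X,Y]&=\varphi[[X,Y'],Y'']+\varphi[Y',[X,Y'']]\\
&=[[\varphi X,\varphi Y'],\varphi Y'']+[\varphi Y',[\varphi X,\varphi Y'']]
=[\varphi X,[\varphi Y',\varphi Y'']]=[\varphi X,\varphi Y].\qedhere
\end{align*}
\end{proof}

Regard $V_\R=\HH^9$ as a complex symplectic space of dimension $18$. The complexified Lie algebra of $\LL_S$ is then $\Sym^2W_S$, and $\dim_\C U=4$. By \eqref{eq:bracket}, we obtain:
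\begin{equation}\label{eq:generate}
\text{if points }v_1,\dots,v_k\text{ span a nondegenerate }S,\text{ then the groups }\LL_{v_i}\text{ generate }\LL_S.
\end{equation}

\subsection{Proof of Theorem \ref{thm:rigid}}
Write $g_h$ for the hyperbolic factor in the Jordan decomposition of $g$. Theorem \ref{thm:corlette} gives
\begin{equation}\label{eq:hyp}
\rho(\gamma)_h=\rho_\ell(\gamma_h)\qquad\text{for }\gamma\in\Gamma'\cap\LL_\ell.
\end{equation}
Let $S$ be either $\ell$ or a point on $\ell$. The elements $\log\gamma_h$, for $\gamma\in\Gamma'\cap\LL_S$, span a nonzero subspace of the Lie algebra of $\LL_S$ that is invariant under a lattice. By Borel density, they span this simple Lie algebra. So \eqref{eq:hyp} determines $\rho_\ell$ on $\LL_S$. In particular, \emph{if two lines $\ell,\ell'\in\langle t\rangle\cL$ contain the same point $v$, then $\rho_\ell$ and $\rho_{\ell'}$ agree on $\LL_v$.}

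Fix $n\in\Z$, and put $Z_i=t^nb_i\otimes\HH$. The complexified differentials of the representations $\rho_{t^n(b_i+b_j)}$ agree on their overlaps. They therefore define a linear map on $\Sym^2V_\R$, which is a homomorphism by Lemma \ref{lem:CT}. It is real by \eqref{eq:generate}. Since $\G$ is simply connected, it integrates to a representation $\Phi_n:\G\to\GL_d(\R)$.

We claim that $\Phi_n$ restricts to $\rho_\ell$ for every $\ell\in t^n\cL$. We argue by induction along the list in Proposition \ref{prop:config} (3). The claim holds for the initial lines. Each later line $\ell$ is spanned by two points $v,v'$ lying on earlier lines. Then $\rho_\ell$ and $\Phi_n$ agree on $\LL_v$ and on $\LL_{v'}$, and hence on $\LL_\ell$ by \eqref{eq:generate}.

By Proposition \ref{prop:config} (4), each point $t^ny_j$ lies on a line of $t^n\cL$ and on a line of $t^{n+1}\cL$. So $\Phi_n$ and $\Phi_{n+1}$ agree on the groups $\LL_{t^ny_j}$, which generate $\G$. Thus all the $\Phi_n$ are equal to one representation $\Phi$.

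Finally, let $t^k\in\Gamma'$. By \eqref{eq:hyp}, the representations $g\mapsto\rho(t^k)\Phi(g)\rho(t^k)^{-1}$ and $g\mapsto\Phi(t^kgt^{-k})$ agree on each $\LL_\ell$. Hence they agree on $\G$, which proves the last assertion.\qed

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{lem:lattice} and Selberg's lemma, the given lattice contains a torsion-free finite-index subgroup of a group $\Gamma$ as above. This subgroup is hyperbolic and satisfies (1), by Proposition \ref{prop:Gamma}.

\smallskip\noindent(2) Suppose that a finite-index subgroup $\Gamma'$ has a $\Theta$-divergent representation. After passing to a further finite-index subgroup, we may assume that the target is connected and adjoint. Composing with a Pl\"ucker--Tits representation \cite[\S3]{GGKW}, we obtain $\rho:\Gamma'\to\GL_d(\R)$, with $d\ge2$, along which the ratio of the two largest singular values tends to infinity. Let $\Phi$ be given by Theorem \ref{thm:rigid}. Choose $k\ge1$ with $t^k\in\Gamma'$, and put $z=\Phi(t^k)^{-1}\rho(t^k)$. Fix $\ell\in\cL$ and a loxodromic element $\gamma\in\Gamma'\cap\LL_\ell$. The matrices $\Phi(\gamma_h)^{-m}\rho(\gamma^m)$, for $m\in\Z$, lie in a compact subgroup. So divergence implies that the largest eigenvalue of $\Phi(\gamma_h)$ is simple. Its eigenline lies in a single isotypic component $M_0$ of $\C^d$ under $\Phi(\G)$, and this component must be irreducible. Write $\C^d=M_0\oplus M_1$, where $M_1$ is the sum of the other components. The matrix $z$ preserves this splitting, and acts on $M_0$ by a scalar.

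We claim that the largest eigenvalue of $\Phi(t)$ on $M_0$ is not simple. Let $H_1$ and $H_2$ generate the boosts in the two copies of $E$, normalized so that $t=\exp((H_1+H_2)\log\lambda)$. They span a maximal split abelian subalgebra, and the Weyl group acts on them by signed permutations. The element $\gamma_h$ is conjugate to $\exp(sH_1)$ for some $s>0$. So the largest eigenvalue $a$ of $H_1$ on $M_0$ is simple. It is positive, since $d\ge2$. The highest restricted weight of $M_0$ therefore has the form $(a,b)$. As $(a,-b)$ is also a weight, $b=0$. The element $H_1+H_2$ is dominant, so its largest eigenvalue on $M_0$ is $a$. This value is taken by both of the weights $(a,0)$ and $(0,a)$, which proves the claim.

Consider the block diagonal matrices
\[
g_{n,m}=z^n\,\Phi(t^{kn}\gamma_h^m),\qquad n,m\ge0.
\]
They differ from $\rho(t^{kn}\gamma^m)$ by a factor in a fixed compact group. The cosets $t^{kn}\langle\gamma\rangle$ are distinct. So the ratio of the two largest singular values of $g_{n,m}$ tends to infinity as $n\to\infty$, uniformly in $m$. Let $a_i(n,m)$ be the norm of $g_{n,m}$ on $M_i$.

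By the claim, the two largest singular values of $g_{n,0}$ on $M_0$ are comparable. Hence, for large $n$, we must have $M_1\ne0$ and $a_0(n,0)<a_1(n,0)$. On the other hand, for fixed $n$, the ratio $a_0(n,m)/a_1(n,m)$ tends to infinity with $m$, because the largest eigenvalue of $\Phi(\gamma_h)$ occurs only in $M_0$. This ratio changes by a uniformly bounded factor when $m$ increases by one. So for every large $n$ there is $m$ for which $a_0(n,m)$ and $a_1(n,m)$ are uniformly comparable. The two largest singular values of these matrices $g_{n,m}$ are then uniformly comparable, a contradiction.

\smallskip\noindent(3) Suppose that $\Gamma'$ embeds discretely in a semisimple Lie group with Lie algebra $\mathfrak h$. Let $\rho$ be the composition with the adjoint representation. Since $\rho(\Gamma'\cap\LL_\ell)$ is unbounded, $\Phi$ is nontrivial. The algebraic group $\mathrm{Aut}(\mathfrak h)$ has Lie algebra $\mathfrak h$, and this contains the logarithms of the hyperbolic parts of its elements. By \eqref{eq:hyp} and \eqref{eq:generate}, the differential of $\Phi$ takes values in $\mathfrak h$. It is injective because $\mathfrak{sp}(7,2)$ is simple.\qed

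\subsection{Proof of Corollary \ref{cor}}
Take $K=\Q(\sqrt2)$ and $\alpha=\sqrt2$, and let $D$ be the Hamilton quaternions over $K$. The action on $\cO_D^9\cong\Z^{72}$ embeds $\Lambda$ in $\mathsf{SL}_{72}(\Z)$. The norm of the image of $\gamma$ is comparable to $\|\gamma\|$, because the other conjugate of $\G$ is compact. So $\Gamma$ is undistorted in $\mathsf{SL}_{72}(\R)$, and hence in $\mathsf{SL}_{72}(\Z)$. The algebra $\mathfrak{sp}(7,2)$ is simple of real rank two, so it does not embed in a product of rank 1 Lie algebras. Now apply Theorem \ref{main} (2) and (3) to a torsion-free finite-index subgroup of $\Gamma$.\qed

\section{Cocompact actions on convex projective sets}\label{sec:6}

In this section we prove Theorem \ref{main:convex}. Its second assertion follows from Theorem \ref{main} (2) and \cite[Thm. 1.15]{DGK1}. For the first, we let $\Gamma$ act on Hermitian matrices, as is done for Anosov groups with symmetric matrices in \cite{Z}. The additivity \eqref{eq:additive} takes the place of the Anosov condition. We write $\asymp$ for equality up to a uniformly bounded factor.

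\begin{lemma}\label{lem:center}
Let $f(\gamma)=\sum_xa_xe^{2\dist(x,\gamma)}$, where $x$ runs over a nonempty finite subset of $\Gamma$ and $a_x>0$. If $y$ minimizes $f$ on $\Gamma$, then $f(\gamma)\asymp f(y)e^{2\dist(y,\gamma)}$ for all $\gamma\in\Gamma$, with constants independent of $f$.
\end{lemma}

\begin{proof}
The upper bound follows from the triangle inequality. For the lower bound, fix a large constant $r$. By minimality, we may assume that $\dist(y,\gamma)\ge r$. Identify $\Gamma$ with an orbit in $\cG$. There is $y'\in\Gamma$ within a bounded distance of a geodesic $[y,\gamma]$, with $\dist(y,y')=r+O(1)$. Triangles in $\cG$ are slim, so for each $x\in\Gamma$ the point $y'$ is close to $[y,x]$ or to $[x,\gamma]$. By \eqref{eq:additive}, one of the following holds, with $C$ independent of $r$:
\begin{enumerate}[label=(\roman*)]
\item $\dist(x,y')\le\dist(x,y)-r+C$;
\item $\dist(x,\gamma)\ge\dist(x,y)+\dist(y,\gamma)-2r-C$.
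\end{enumerate}
We may also assume that $\dist(y,y')\le r+C$. Let $\theta$ be the fraction of the sum $f(y)$ contributed by the $x$ that satisfy (ii). Then
\[
1\le f(y')/f(y)\le e^{2C-2r}+\theta e^{2C+2r}.
\]
Choose $r$ so that $e^{2C-2r}\le1/2$. Then $\theta$ is bounded below by a positive constant, and (ii) gives $f(\gamma)\ge\theta e^{-4r-2C}f(y)e^{2\dist(y,\gamma)}$.
\end{proof}

\subsection{Proof of Theorem \ref{main:convex}}
Rescale the coordinates of $V_\R$ so that $|\cdot|$ is the standard norm and $h$ has matrix $J=\mathrm{diag}(\mathrm I_7,-\mathrm I_2)$. Let $\mathcal H$ be the space of Hermitian $9\times9$ quaternionic matrices $A$ with $\operatorname{Re}\tr(JA)=0$. The group $\G$ acts on it by $g\cdot A=gAg^*$. This representation has dimension $152$ and kernel $\{\pm1\}$. It is irreducible, since its complexification is the primitive part of $\bigwedge^2\C^{18}$. It preserves the nondegenerate form $\langle A,A'\rangle=\operatorname{Re}\tr(JAJA')$. By Borel density and \eqref{eq:generate}, every finite-index subgroup of $\Gamma$ is Zariski dense in $\G$. So $\Gamma$ acts strongly irreducibly on $\mathcal H$.

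The matrix $A_0=\mathrm{diag}(2\mathrm I_7,7\mathrm I_2)\in\mathcal H$ is positive definite and commutes with $J$. Hence
\begin{equation}\label{eq:coefficient}
\langle x\cdot A_0,\gamma\cdot A_0\rangle\asymp\|x^{-1}\gamma\|^2=e^{2\dist(x,\gamma)}\qquad\text{for }x,\gamma\in\Gamma.
\end{equation}
Consider the closed convex $\Gamma$-invariant cone
\[
\mathcal K=\{A\in\mathcal H:\langle A,\gamma\cdot A_0\rangle\ge0\text{ for all }\gamma\in\Gamma\}.
\]
It contains no line, since $\Gamma\cdot A_0$ spans $\mathcal H$. Its interior contains $A_0$, by \eqref{eq:coefficient} and the bound $|\langle A,\gamma\cdot A_0\rangle|=O(\|A\|\|\gamma\|^2)$. So the interior of $\mathcal K$ projects to a $\Gamma$-invariant properly convex open set $\Omega\subset\mathbb P(\mathcal H)$.

Let $A=\sum_xa_x\,x\cdot A_0$ be a finite positive combination of orbit points. Let $f$ and $y$ be as in Lemma \ref{lem:center}, and put $A'=f(y)\,y\cdot A_0$. The lemma and \eqref{eq:coefficient} give
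\[
\langle A,\gamma\cdot A_0\rangle\asymp f(\gamma)\asymp\langle A',\gamma\cdot A_0\rangle\qquad\text{for all }\gamma\in\Gamma.
\]
So $CA-A'$ and $CA'-A$ lie in $\mathcal K$ for a uniform constant $C$. This bounds the Hilbert distance from $[A]$ to $[y\cdot A_0]$. Therefore the closed convex hull of the orbit of $[A_0]$ in $\Omega$ lies within a bounded Hilbert distance of that orbit. The Hilbert metric is proper, so $\Gamma$ acts cocompactly on this hull. The same holds for any torsion-free finite-index subgroup of $\Gamma$, and such a subgroup embeds discretely in $\mathsf{PGL}(\mathcal H)$.\qed

\begin{thebibliography}{99}
\bibitem{BC} M. Baker and D. Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. 1 (2008).
\bibitem{BHW} N. Bergeron, F. Haglund and D. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011).
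\bibitem{BPS} J. Bochi, R. Potrie and A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).
\bibitem{BS} M. Bonk and O. Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. 10 (2000).
\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{CST} R. Canary, M. Stover and K. Tsouvalas, \emph{New nonlinear hyperbolic groups}, Bull. Lond. Math. Soc. 51 (2019).
\bibitem{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.
\bibitem{Cor} K. Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. 135 (1992).
\bibitem{DGK1} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Convex cocompact actions in real projective geometry}, arXiv:1704.08711.
\bibitem{DGK2} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Combination theorems in convex projective geometry}, arXiv:2407.09439.
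\bibitem{DT} S. Dey and K. Tsouvalas, \emph{Anosov representations of amalgams}, arXiv:2504.21802.
\bibitem{DFWZ} S. Douba, B. Fl\'echelles, T. Weisman and F. Zhu, \emph{Cubulated hyperbolic groups admit Anosov representations}, arXiv:2309.03695.
\bibitem{DoT} S. Douba and K. Tsouvalas, \emph{Matrix entries, unipotents, and linearity of amalgams}, arXiv:2603.23969.
\bibitem{FH} D. Fisher and T. Hitchman, \emph{Strengthening Kazhdan's property (T) by Bochner methods}, Geom. Dedicata 160 (2012).
\bibitem{GS} M. Goldstein and W. Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001).
\bibitem{GGKW} F. Gu\'eritaud, O. Guichard, F. Kassel and A. Wienhard, \emph{Anosov representations and proper actions}, Geom. Topol. 21 (2017).
\bibitem{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).
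\bibitem{Ham} E. Hamilton, \emph{Double coset separability of abelian subgroups of hyperbolic $n$-orbifold groups}, Proc. Amer. Math. Soc. 143 (2015).
\bibitem{Kap} M. Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. 9 (2005).
\bibitem{KLP} M. Kapovich, B. Leeb and J. Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings}, Geom. Topol. 22 (2018).
\bibitem{Lab} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).
\bibitem{TT} N. Tholozan and K. Tsouvalas, \emph{Linearity and indiscreteness of amalgamated products of hyperbolic groups}, Int. Math. Res. Not.
\bibitem{Ts1} K. Tsouvalas, \emph{Quasi-isometric embeddings inapproximable by Anosov representations}, J. Inst. Math. Jussieu 22 (2023).
\bibitem{Ts2} K. Tsouvalas, \emph{Robust quasi-isometric embeddings of virtually free groups}, arXiv:2603.25098.
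\bibitem{WM} D. Witte Morris, \emph{Introduction to arithmetic groups}, Deductive Press, 2015.
\bibitem{Z} A. Zimmer, \emph{Projective Anosov representations, convex cocompact actions, and rigidity}, arXiv:1704.08582.
\end{thebibliography}

\end{document}
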